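# Sharp vertical versus horizontal inequalities near $L_1$ on nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the optimal constant in the scalar vertical versus horizontal inequality of Lafforgue and Naor has order $(p-1)^{-1/4}$, as conjectured by Naor and Young. We extend the inequality to the endpoint $p=1$ on every simply connected nilpotent Lie group, with the optimal exponent for scalar functions and the optimal threshold exponent for uniformly convex targets. It follows that the ball of radius $n$ in any group of polynomial growth that is not virtually abelian has $L_p$ distortion at least a constant multiple of $(\log n)^{1/4}+(p-1)^{1/4}(\log n)^{1/2}$, uniformly in $p\in[1,2]$. For the Heisenberg group we prove a matching upper bound.

## 1. Introduction

Let $\mathcal N$ be a simply connected nilpotent Lie group with Haar measure, and let $Y_1,\dots,Y_m$ be left-invariant vector fields. Fix $j\ge2$ and a linear combination $v$ of brackets of length $j$ in the $Y_i$. For a Banach space $X$ and $f\in C_c^\infty(\mathcal N;X)$, put $\nabla f=(Y_1f,\dots,Y_mf)$ and
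$$
\Delta_tf(x)=f(x\exp(tv))-f(x),\qquad
\mathcal V_{p,r}(f)=\Big(\int_0^\infty\Big(\frac{\|\Delta_tf\|_p}{t^{1/j}}\Big)^r\frac{dt}t\Big)^{1/r}.
$$
We give $X^m$ the $\ell_2$-sum norm, written $|\cdot|$. The *Heisenberg case* is the three-dimensional Heisenberg group with $m=j=2$ and $v=[Y_1,Y_2]\neq0$. We write $c_X$ for bi-Lipschitz distortion into $X$, $c_p=c_{L_p}$, and $B_n$ for a word ball of radius $n$.

### Previous results

Lafforgue and Naor [LN], extending [ANT], proved in the Heisenberg case that
$$\mathcal V_{p,q}(f)\lesssim_{X,p,q}\|\nabla f\|_p\qquad(1<p\le q)\tag{1}$$
whenever $X$ has modulus of convexity of power type $q$. To my knowledge, the strongest later results are the following.

* Ryoo [R] extended (1) to nilpotent groups for central $v$, and to noncentral directions of Carnot groups for $L_p$ targets. These results require $p>1$.
* Naor and Young proved the scalar inequality $\mathcal V_{1,4}(f)\lesssim\|\nabla f\|_1$ in the Heisenberg case, and showed that $c_1(B_n)\asymp(\log n)^{1/4}$ there [NY2]. For the higher-dimensional Heisenberg groups the exponent $4$ becomes $2$ [NY1].
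* For $X=\mathbb R$ and $q=2$, the best known constant in (1) is $O((p-1)^{-1/2})$ [NY2, Theorem 1.3]. Conjecture 1.4 of [NY2] asserts that it is $O((p-1)^{-1/4})$.
* Extending Cheeger and Kleiner [CK], the authors of [EGLNN] proved that no nonabelian simply connected nilpotent Lie group embeds quasi-isometrically into $L_1$. Their proof gives no rate, and quantitative versions are left as conjectures in [R].

### New results

**Theorem 1.** There is $C=C(\mathcal N,Y_1,\dots,Y_m,v,j)$ such that, for all $p\in[1,2]$ and all real-valued $f$,
$$\mathcal V_{p,2j}(f)+(p-1)^{\frac{j-1}{2j}}\,\mathcal V_{p,2}(f)\le C\|\nabla f\|_p.\tag{2}$$
By Hölder's inequality, $\mathcal V_{p,r}(f)\le C(p-1)^{\frac1{2j}-\frac1r}\|\nabla f\|_p$ for $1<p\le2$ and $2\le r\le2j$.

On the free nilpotent group of rank $2$ and step $j$, with $v=\operatorname{ad}_{Y_1}^{j-1}Y_2$, this dependence on $p$ is optimal for every such $r$, and at $p=1$ no exponent $r<2j$ is possible.

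The Heisenberg case proves Conjecture 1.4 of [NY2].

**Theorem 2.** Let $X$ have modulus of convexity of power type $q\in[2,\infty)$. With constants independent of $f$:

(a) $\mathcal V_{1,r}(f)\lesssim\|\nabla f\|_1$ for every $r>\max\{q,2j\}$;

(b) $\mathcal V_{p,q}(f)\lesssim\|\nabla f\|_p$ for $1<p\le q$, whether or not $v$ is central.

**Theorem 3.** Let $\Gamma$ be a finitely generated group of polynomial growth that is not virtually abelian. For all $n\ge2$ and $p\in[1,2]$,
$$c_p(B_n)\gtrsim_\Gamma(\log n)^{1/4}+(p-1)^{1/4}(\log n)^{1/2}.\tag{3}$$
For the three-dimensional discrete Heisenberg group, the reverse inequality holds with a universal constant. Moreover, if $X$ is as in Theorem 2, then $c_{L_1(X)}(B_n)\gtrsim_{\Gamma,X,r}(\log n)^{1/r}$ for every $r>\max\{q,4\}$.

In the Heisenberg case, the threshold in Theorem 2(a) cannot be lowered. Theorem 1 forces $r\ge4$. For $X=\ell_q$, the argument of Section 7 and the bound $c_q(B_n)\lesssim(\log n)^{1/q}$ from [LN] force $r\ge q$. I do not settle the borderline exponent for general $X$.

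The discretization in [LN, §3] is valid for all $p\ge1$. It turns the Heisenberg cases of Theorems 1 and 2 into inequalities on word balls, in the form stated there.

### Method

We average $\nabla f$ over nested random partitions, which gives a martingale. The changes in the *direction* of this martingale are square summable, even when $p=1$. To exploit this, we choose the cells adaptively, thin in the current direction of the martingale and long in the orthogonal horizontal directions.

The qualitative link between a constant horizontal normal and vertical invariance goes back to [FSS, CK]. The use of elongated boxes, and of layers of elongated bumps in Section 6, comes from [NY2]. The random partitions are of the type used in [CKR], and martingales built from such partitions appear in [NT]. No theorem of [NY1, NY2] is used.

## 2. Preliminaries

Until Section 5, implicit constants depend only on the group data. In particular, they do not depend on $p$.

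### Reduction to a free group

Let $G$ be a free nilpotent Lie group of rank $m\geq 2$, of step at least $j$ and at least the step of $\mathcal N$. Denote its generators by $X_1,\dots,X_m$, its layers by $\mathfrak g_i$, its dilations by $\delta_R$, and its homogeneous dimension by $D$. Let $\pi:G\to\mathcal N$ be the homomorphism sending $X_i$ to $Y_i$. Lift $v$ to $\mathfrak g_j$ using the same Lie polynomial.

An inequality $\mathcal V_{p,r}(f)\le C\|\nabla f\|_p$ with $r\ge p$ passes from $G$ to $\mathcal N$ by the usual transference argument. Take $\chi\in C_c^\infty(G)$ with $\|\chi\|_p=1$, and put
$$F_y(g)=R^{-D/p}\chi(\delta_{1/R}g)f(y\pi(g)),\qquad y\in\mathcal N.$$
As $R\to\infty$, we have $\int\|\nabla F_y\|_p^p\,dy\to\|\nabla f\|_p^p$ and, for each $t$, $\int\|\Delta_tF_y\|_p^p\,dy\to\|\Delta_tf\|_p^p$. Apply the inequality to each $F_y$, then use Minkowski's integral inequality and Fatou's lemma. Minkowski's inequality also extends such an inequality from the target $X$ to the target $L_p(X)$.

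We therefore work on $G$. Let $d$ be its Carnot–Carathéodory metric, and let $B(R)$ be the open ball of radius $R$ about the identity $e$.

Each $A\in GL_m(\mathbb R)$ extends from $\mathfrak g_1=\mathbb R^m$ to an automorphism $\alpha_A$ of $G$ and of its Lie algebra. Put $d_A(x,y)=d(\alpha_A^{-1}x,\alpha_A^{-1}y)$, with open balls $B_A(x,R)$. Then
$$d_A\le\|A^{-1}A'\|\,d_{A'},\qquad\nabla(f\circ\alpha_A)=A^{\mathsf T}(\nabla f)\circ\alpha_A.$$

### Shapes

Set $\tau=1-1/j$. For a unit vector $\nu\in\mathbb R^m$, let $P_\nu$ and $P_\nu^\perp$ be the orthogonal projections onto $\mathbb R\nu$ and $\nu^\perp$. A *shape* is a symmetric matrix of the form
$$S(\eta,\nu)=\eta^{-\tau}(\eta P_\nu+P_\nu^\perp),\qquad0<\eta\le1.$$

**Lemma 2.1.**

(i) The vectors $\alpha_S^{-1}v$, with $S$ a shape, form a bounded subset of $\mathfrak g_j$.

(ii) There is $\Lambda=\Lambda(j)\ge1$ with the following property. If $2^{-j}\le\eta'/\eta\le2^j$ and $|P_\nu^\perp\nu'|\le2^j\eta$, then $S=S(\eta,\nu)$ and $S'=S(\eta',\nu')$ satisfy $\|S'S^{-1}\|,\|SS'^{-1}\|\le\Lambda$.

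*Proof.* (i) Expand $v$, with bounded coefficients, in brackets of an orthonormal basis containing $\nu$. A nonzero bracket of length $j$ contains $\nu$ some number $i\le j-1$ of times. The map $\alpha_S^{-1}$ multiplies it by $\eta^{j-1-i}\le1$.

(ii) We have $|S\xi|\asymp\eta^{-\tau}(\eta|\xi|+|P_\nu^\perp\xi|)$ and $\|P_\nu-P_{\nu'}\|=|P_\nu^\perp\nu'|$. Hence $|S'\xi|\asymp_j|S\xi|$. ∎

### A representation formula

Call a function *$(A,\rho)$-balanced* if it is a finite sum of functions of integral zero, carried by disjoint sets of $d_A$-diameter at most $\rho$.

**Lemma 2.2.** There are $C_1\ge1$ and $\gamma>0$ with the following property. Let $A=sS$, where $s>0$ and $S$ is a shape, and let $0\le t\le s^j$. Then there is a linear operator $\mathcal K$ on bounded measurable functions $F:G\to X^m$ such that:

(a) $\Delta_tf=\mathcal K\nabla f$;

(b) $\mathcal KF(x)$ depends only on the restriction of $F$ to $B_A(x,C_1)$, and vanishes if $F$ is constant there;

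(c) for $1\le p\le\infty$ we have $\|\mathcal KF\|_p\le C_1\|AF\|_p$, and $\|\mathcal KF\|_p\le C_1\rho^\gamma\|AF\|_p$ if $F$ is $(A,\rho)$-balanced with $\rho\le1$.

*Proof.* First note that if $\varphi\in C_c^\infty(G)$ has integral zero, there is $W\in C_c^\infty(G;\mathbb R^m)$ with $\int\varphi f=\int\langle W,\nabla f\rangle$ for all smooth $f$. Indeed, in exponential coordinates $\varphi$ is the divergence of a smooth compactly supported field, by successive one-dimensional integrations. Expand this field in a left-invariant frame. Each frame field is a linear combination of products of the $X_i$, so we can integrate by parts until only one derivative remains on $f$. This construction takes bounded families in $C_c^\infty$ to bounded families.

By Lemma 2.1(i), the point $z=\alpha_A^{-1}\exp(tv)$ lies in a fixed compact subset of $\exp\mathfrak g_j$. Fix $\zeta\in C_c^\infty(G)$ of integral one, and put $I_lf=\int\zeta(y)f(\delta_{2^{-l}}y)\,dy$. By the first paragraph and scaling,
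$$I_{l+1}f-I_lf=\int\langle W_l,\nabla f\rangle,\qquad W_l=2^{(D-1)l}\,W_0\circ\delta_{2^l},$$
for some $W_0\in C_c^\infty(G;\mathbb R^m)$. Sum this over $l\geq0$, both for $f$ and for $f(z\,\cdot)$, and apply the first paragraph to $\zeta(z^{-1}\cdot)-\zeta$. We obtain
$$f(z)-f(e)=\int\langle V,\nabla f\rangle,\qquad V=\sum_{l\ge0}V_l,$$
where the $V_l$ are supported in a fixed ball $B(C)$ and satisfy $\|V_l\|_1\lesssim2^{-l}$ and $\operatorname{Lip}_d(V_l)\lesssim2^{Dl}$. Taking $f$ to be a first-layer coordinate shows that $\int V=0$.

Define
$$\mathcal KF(x)=\int\langle V(y),AF(x\alpha_Ay)\rangle\,dy.$$
Then (a) and (b) hold. The first bound in (c) follows from right invariance of Haar measure.

For the second bound, choose $L\geq0$ with $2^{(D+1)L}\asymp1/\rho$. The function $y\mapsto AF(x\alpha_Ay)$ is $(\mathrm{Id},\rho)$-balanced. On each of its pieces that meets $B(C)$, we may therefore subtract from $\sum_{l<L}V_l$ its value at one point of that piece. This gives $\|\mathcal KF(x)\|\le\int\kappa(y)|AF(x\alpha_Ay)|\,dy$, where
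$$\kappa=C'\rho\,2^{DL}\,\mathbf 1_{B(C+1)}+\sum_{l\ge L}|V_l|.$$
The kernel $\kappa$ does not depend on $x$, and $\|\kappa\|_1\lesssim\rho^{1/(D+1)}$. ∎

## 3. Adaptive random partitions

Fix $\theta>0$ so small that
$$16DC_1\theta\Lambda\le1,\qquad\Lambda(\theta\Lambda)^\gamma\le\tfrac12.\tag{4}$$
Let $f\in C_c^\infty(G;X)$ satisfy $\|\nabla f\|_p=1$, and put
$$\beta_k=\theta^{-k}\sup_{0\le t\le\theta^{jk}}\|\Delta_tf\|_p\qquad(k\ge0).$$
The part of $\mathcal V_{p,r}(f)$ with $t\le1$ is $O(\|\beta\|_{\ell_r})$. A bound for this part that holds for all $f$ gives the same bound for $\mathcal V_{p,r}(f)$: apply it to $f\circ\delta_R$, suitably normalized, and let $R\to\infty$. So it suffices to estimate $\|\beta\|_{\ell_r}$.

Let $E_0=\bigcup_{0\le t\le1}\operatorname{supp}\Delta_tf$, and let $E$ be a ball containing the $C_1$-neighbourhood of $E_0$. We construct nested finite partitions $\mathcal P_k$ of $E$, starting from $\mathcal P_0=\{E\}$.

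Each cell $Q\in\mathcal P_k$ receives a shape $S_k(Q)$, determined by $f$, by $Q$, and by the ancestors of $Q$. We regard $S_k$ as a function on $E$. The rule for choosing shapes will be specified later. For now we require only that
$$S_0=\mathrm{Id},\qquad\|S_{k+1}S_k^{-1}\|\le\Lambda,\qquad \|S_kS_{k+1}^{-1}\|\le\Lambda.\tag{5}$$
Put $A_k=\theta^kS_k$. Since shapes are symmetric, $\|A_k^{-1}A_{k+1}\|\le\theta\Lambda$.

To subdivide $Q\in\mathcal P_k$, use the metric $d_A$ with $A=A_k(Q)$. Sample independent uniform points in the $1$-neighbourhood of $Q$. Assign each point of $Q$ to the first sample at distance less than $1/2$ from it. Almost surely this produces finitely many cells, each of $d_A$-diameter at most $1$.

A ball $B_A(x,\rho)\subset Q$ with $\rho\le1/4$ stays in one cell if the first sample in $B_A(x,\frac12+\rho)$ lies in $B_A(x,\frac12-\rho)$. So it is cut with probability at most
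$$1-\Big(\frac{1-2\rho}{1+2\rho}\Big)^D\le4D\rho.\tag{6}$$

Let $Q_i(x)$ be the cell of $\mathcal P_i$ containing $x$, and define
$$\Omega_k=\{x\in E:\ B_{A_i(x)}(x,C_12^{i-k})\subset Q_i(x)\text{ for all }0\le i\le k\}.$$
For $x\in E_0$, the condition with $i=0$ always holds. The $i$th ball lies in $B_{A_{i-1}(x)}(x,\theta\Lambda C_12^{i-k})$, which in turn lies in the $(i-1)$th ball. Conditioning successively and using (4) and (6), we get
$$\mathbb P(x\notin\Omega_k)\le\sum_{i\le k}4D\theta\Lambda C_12^{i-k}\le\tfrac12.$$
Therefore the random variables
$$b_k=\theta^{-k}\sup_{0\le t\le\theta^{jk}}\|\mathbf 1_{\Omega_k}\Delta_tf\|_p$$
satisfy
$$\beta_k\le2(\mathbb E\,b_k^r)^{1/r}\qquad(r\ge p).\tag{7}$$

From now on we fix a realization of the partitions. All estimates will be uniform in this realization.

Let $M_k$ be the average of $\nabla f$ on the cells of $\mathcal P_k$, with value $0$ on null cells. Write $dM_k=M_k-M_{k-1}$. Then $(M_k)$ is a martingale on $E$ with $\|M_k\|_p\le1$. The cell diameters tend to zero, so $M_k\to\nabla f$ in $L_\infty(E)$.

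**Proposition 3.1.** $\displaystyle b_k\lesssim\sum_{l\ge k}2^{k-l}\|S_l\,dM_{l+1}\|_p$.

*Proof.* Fix $Q\in\mathcal P_k$ and $t\le\theta^{jk}$, and apply Lemma 2.2 with $A=A_k(Q)$. On $Q\cap\Omega_k$, parts (a) and (b) give
$$\Delta_tf=\sum_{l\ge k}\mathcal K(\mathbf 1_Q\,dM_{l+1}).$$
For $l>k$, the function $\mathbf 1_Q\,dM_{l+1}$ has integral zero on each cell of $\mathcal P_l$. It is therefore $(A,(\theta\Lambda)^{l-k-1})$-balanced. Also, (5) gives
$$|A\,dM_{l+1}|\lesssim\theta^k\Lambda^{l-k}|S_l\,dM_{l+1}|\quad\text{on }Q.$$
By part (c) and (4),
$$\|\Delta_tf\|_{L_p(Q\cap\Omega_k)}\lesssim\theta^k\sum_{l\ge k}2^{k-l}\|S_l\,dM_{l+1}\|_{L_p(Q)}.$$
Take the $\ell_p$ norm over $Q$. ∎

## 4. Proof of inequality (2)

Here $X=\mathbb R$ and $1\le p\le2$. Put $u_k=M_k/|M_k|$, using a fixed unit vector where $M_k=0$. Define
$$a_0=1,\qquad a_k=|u_k-u_{k-1}|\quad(k\geq1),\qquad H_k=\sum_{i=0}^k(2/3)^{k-i}a_i.$$

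### Square summability of the changes of direction

**Lemma 4.1.** $\sum_k\|H_kM_k\|_p^2\lesssim1$ and $(p-1)\sum_k\|dM_{k+1}\|_p^2\lesssim1$.

*Proof.* For a conditional expectation $\mathsf E$ and $1<p\le2$, the inequality of Ricard and Xu [RX] states that
$$\|\mathsf Eg\|_p^2+(p-1)\|g-\mathsf Eg\|_p^2\le\|g\|_p^2.$$
Applying it to each coordinate and telescoping proves the second assertion.

For the first, let $x=|x|u$ and $y=|y|u'$, where $u,u'$ are unit vectors, and put $c=\langle u,u'\rangle$. We use the convention $0^0=1$. Young's inequality gives $p|x|^{p-1}|y|c\le(p-1)|x|^p+|y|^pc_+^p$. Hence
$$|y|^p-|x|^p-p|x|^{p-1}\langle u,y-x\rangle\ge|y|^p(1-c_+^p)\ge\tfrac14|y|^p|u-u'|^2.$$

Put $Z_k=\|M_k\|_p^p\le1$ and $Z_{-1}=0$. Take $x=M_{i-1}$ and $y=M_i$, and integrate. The linear term vanishes, so
$$\int a_i^2|M_i|^p\le4(Z_i-Z_{i-1}).$$
This also holds for $i=0$.

The function $a_i^2\le4$ is constant on the cells of $\mathcal P_i$. For $k\geq i$, the function $|M_k|^p-|M_i|^p$ has nonnegative integral on each of these cells. Together with Hölder's inequality, this gives
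$$\|a_iM_k\|_p^2\le\int a_i^2|M_k|^p\le4(Z_k-Z_{i-1})\qquad(k\ge i).$$
Thus $\sum_{k\ge l}\|a_{k-l}M_k\|_p^2\le4(l+1)$. By the triangle inequality,
$$\Big(\sum_k\|H_kM_k\|_p^2\Big)^{1/2}\le\sum_{l\ge0}(2/3)^l\,2\sqrt{l+1}<\infty.\qquad∎$$

### Choosing the shapes

Fix a deterministic sequence $\varepsilon_k\in(0,1]$ with $3/4\le\varepsilon_{k+1}/\varepsilon_k\le4/3$. Set $S_k=S(\eta_k,\nu_k)$, where $(\eta_0,\nu_0)=(1,u_0)$ and
$$
(\eta_{k+1},\nu_{k+1})=
\begin{cases}
(\max\{2^{-j}\eta_k,\varepsilon_{k+1}\},\ u_{k+1})&\text{if }|P_{\nu_k}^\perp u_{k+1}|\le2^j\eta_k,\\
(2^j\eta_k,\ \nu_k)&\text{otherwise.}
\end{cases}
$$
By induction, $\varepsilon_k\le\eta_k\le1$. Lemma 2.1(ii) shows that (5) holds.

**Lemma 4.2.** Pointwise on $E$,
$$\varepsilon_k^\tau|S_k\,dM_{k+1}|\le2\varepsilon_k|dM_{k+1}|+2H_k|M_k|+3H_{k+1}|M_{k+1}|.$$

*Proof.* For a unit vector $u$, let
$$w_k(u)=\eta_k^{-\tau}\max\{\eta_k,|P_{\nu_k}^\perp u|\}.$$
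Then $|S_ku|\le2w_k(u)$, and $w_k$ is $\varepsilon_k^{-\tau}$-Lipschitz.

In the first case of the rule, $w_{k+1}(u_{k+1})=\max\{\frac12\eta_k^{1/j},\varepsilon_{k+1}^{1/j}\}$. In the second case, $w_{k+1}(u_{k+1})=2^{1-j}w_k(u_{k+1})$. So in both cases
$$w_{k+1}(u_{k+1})\le\max\{\tfrac12w_k(u_{k+1}),\ \varepsilon_{k+1}^{1/j}\}.$$
It follows that $U_k=\varepsilon_k^\tau w_k(u_k)$ satisfies
$$U_0\le1,\qquad U_{k+1}\le\max\{\tfrac23(U_k+a_{k+1}),\ \varepsilon_{k+1}\}.$$
Since $\frac23\varepsilon_k\le\varepsilon_{k+1}$, induction gives $U_k\le\varepsilon_k+H_k$.

Now split $dM_{k+1}$ into its components parallel and orthogonal to $u_k$. The orthogonal component is $P_{u_k}^\perp M_{k+1}$, which has norm at most $a_{k+1}|M_{k+1}|$. Since $\|S_k\|\le\varepsilon_k^{-\tau}$,
$$\varepsilon_k^\tau|S_k\,dM_{k+1}|\le2(\varepsilon_k+H_k)|dM_{k+1}|+a_{k+1}|M_{k+1}|.$$
To finish, use $|dM_{k+1}|\le|M_k|+|M_{k+1}|$ and $2H_k+a_{k+1}\le3H_{k+1}$. ∎

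### Conclusion

Given numbers $\sigma_k\ge0$ with $\sum\sigma_k^2=1$, choose
$$\varepsilon_k=\max\Big\{\sqrt{p-1},\ \sup_i(3/4)^{|k-i|}\sigma_i\Big\}.$$
Lemma 4.1 and the bound $\|dM_{k+1}\|_p\le2$ give $\sum\varepsilon_k^2\|dM_{k+1}\|_p^2\lesssim1$. Lemmas 4.1 and 4.2 then give
$$\sum_k\varepsilon_k^{2\tau}\|S_k\,dM_{k+1}\|_p^2\lesssim1.$$
By Proposition 3.1,
$$\varepsilon_k^\tau b_k\lesssim\sum_{l\ge k}(2/3)^{l-k}\varepsilon_l^\tau\|S_l\,dM_{l+1}\|_p,$$
so $\sum\varepsilon_k^{2\tau}b_k^2\lesssim1$. Taking expectations and using (7), we obtain
$$\sum_k\big((p-1)^\tau+\sigma_k^{2\tau}\big)\beta_k^2\lesssim1.$$

The first term gives $(p-1)^{\tau/2}\|\beta\|_{\ell_2}\lesssim1$. The numbers $\beta_k$ do not depend on $\sigma$, and $(\sigma_k^{2\tau})$ is an arbitrary nonnegative unit vector of $\ell_{j/(j-1)}$. By duality, the second term gives $\|\beta\|_{\ell_{2j}}\lesssim1$. This proves (2). ∎

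## 5. Proof of Theorem 2

Take $S_k=\mathrm{Id}$ for all $k$. Constants may now also depend on $X,p,q,r$.

By Figiel's theorem [F], the spaces $X^m$ and $L_p(X^m)$, $1<p\le q$, have modulus of convexity of power type $q$. Equivalently [BCL, Proposition 7], each of them satisfies, for some $\kappa>0$,
$$\Big\|\frac{x+y}2\Big\|^q+\kappa\|x-y\|^q\le\frac{\|x\|^q+\|y\|^q}2.\tag{8}$$

### Part (b)

We follow Pisier's martingale argument [P]. Since $\|M_k\|_p\le\|(M_k+M_{k+1})/2\|_p$, inequality (8) gives
$$2\kappa\|dM_{k+1}\|_p^q\le\|M_{k+1}\|_p^q-\|M_k\|_p^q.$$
Sum over $k$, then apply Proposition 3.1 and (7). ∎

### Part (a)

Let $p=1$, $r_0=\max\{q,2j\}$ and $Z_k=\|M_k\|_1$. Fix $\delta\in(0,1/2)$, and let $L=\lceil C_2\log(1/\delta)\rceil$ with $C_2$ sufficiently large. We shall prove that
$$\#\{k:b_k>C\delta\}\lesssim L^{2j+1}\delta^{-r_0}.\tag{9}$$
Proposition 3.1 gives $b_k\lesssim1$. So (9) implies $\sum b_k^r\lesssim1$ for $r>r_0$, and then (7) proves (a).

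**Step 1: approximation in finite dimensions.** On each cell of $\mathcal P_k$, choose a projection $\Pi_k$ of $X$ onto the span of the $m$ coordinates of $M_k$, with $\|\Pi_k\|\le m$. Operators on $X$ act coordinatewise on $X^m$. We claim that
$$\|(\mathrm{Id}-\Pi_k)M_l\|_1\lesssim(Z_l-Z_k)^{1/q}\qquad(l\ge k).\tag{10}$$

On a cell where $M_k\neq0$, let $\phi$ be a norming functional of $u=M_k/|M_k|$. For unit $y\in X^m$ we have $|u+y|\ge1+\phi(y)$, so (8) gives $|y-u|^q\lesssim1-\phi(y)$. Since $(\mathrm{Id}-\Pi_k)u=0$, homogeneity yields
$$|(\mathrm{Id}-\Pi_k)y|\lesssim|y|^{1-1/q}(|y|-\phi(y))^{1/q}\qquad(y\in X^m).$$
Where $M_k=0$, this holds with $\phi=0$. Since $\int\phi(M_l)=Z_k$, Hölder's inequality proves (10).

**Step 2: estimates at one scale.** Let $k\ge L$, $Q\in\mathcal P_{k-L}$ and $t\le\theta^{jk}$. Let $S=S(\eta,\nu)$ with $\eta\ge\delta^{2j}$, so that $\|S^{\pm1}\|\le\delta^{-2j}$. Put $A=\theta^kS$.

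For $x\in Q\cap\Omega_k$, the choice of $L$ gives
$$B_A(x,C_1)\subset B_{\mathrm{Id}}(x,C_1\theta^{k}(2\theta)^{-L})\subset Q.$$
Also, $\mathbf 1_Q(\nabla f-M_{k+L})$ is $(A,\theta^{L-1}\delta^{-2j})$-balanced. If $C_2$ is large, Lemma 2.2 therefore gives, for any linear map $T$ from $X$ to $X$ or $\mathbb R$ with $\|T\|\lesssim1$,
$$\theta^{-k}\|T\Delta_tf\|_{L_1(Q\cap\Omega_k)}\lesssim\|S\,TM_{k+L}\|_{L_1(Q)}+\delta^2\|\nabla f\|_{L_1(Q)}.\tag{11}$$

Suppose that $T=x^*$ is a functional. Put
$$a=\int_Q|x^*M_{k+L}|,\qquad a'=\int_Q|x^*M_{k-L}|\le a.$$
Let $\nu$ be the direction of $x^*M_{k-L}$ on $Q$, chosen arbitrarily if this vector vanishes. From $|P_\nu^\perp\xi|^2\le2|\xi|(|\xi|-\langle\xi,\nu\rangle)$ we get
$$\int_Q|P_\nu^\perp x^*M_{k+L}|\le\sqrt{2a(a-a')}.$$
For $a>0$, choose $\eta=\max\{\delta^{2j},\sqrt{1-a'/a}\}$. The first term on the right of (11) is then
$$O(\eta^{1/j}a)=O\big(\delta^2a+(a^{2j-1}(a-a'))^{1/(2j)}\big).$$
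For $a=0$ that term vanishes.

Now let $x^*$ vary with the cell $Q\in\mathcal P_{k-L}$, and put $N_l=\|x^*M_l\|_1$. Summing over $Q$ with Hölder's inequality gives
$$\theta^{-k}\|\mathbf 1_{\Omega_k}x^*\Delta_tf\|_1\lesssim\delta^2+y_k(x^*),\qquad
y_k(x^*)=\big(N_{k+L}^{2j-1}(N_{k+L}-N_{k-L})\big)^{1/(2j)}.\tag{12}$$

**Step 3: summation.** We use a dyadic decomposition in the manner of Christ and Kiselev [ChK]. Choose $h_0$ with $2^{h_0}\asymp\delta^{-q}$. For $0\le h\le h_0$, an *$h$-block* is a nonempty level set of $k\mapsto\lfloor2^hZ_k\rfloor$. The $h$-blocks are intervals of integers, they refine the $(h-1)$-blocks, and there are at most $2^h+1$ of them.

For an $h$-block $J$ contained in the $(h-1)$-block $J'$, put $T_{h,J}=\Pi_{\min J}-\Pi_{\min J'}$. For $h=0$, put $T_{0,J}=\Pi_{\min J}$. These operators have rank and norm at most $2m$, and are constant on the cells of $\mathcal P_{\min J}$. By (10),
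$$\|T_{h,J}M_l\|_1\lesssim2^{-h/q}\qquad(l\in J).$$
Auerbach's lemma provides functionals $x^*_{h,J,i}$, $1\le i\le2m$, constant on the same cells, such that
$$\max_i|x^*_{h,J,i}z|\le\|T_{h,J}z\|\le\sum_i|x^*_{h,J,i}z|\qquad(z\in X).$$
For each of these functionals, $N_l$ is nondecreasing on $J$ and is $O(2^{-h/q})$ there. Telescoping gives, for each $h$,
$$\sum_{J,i}\ \sum_{k:\,k\pm L\in J}y_k(x^*_{h,J,i})^{2j}\lesssim L\,2^{h(1-2j/q)}\lesssim L\,\delta^{2j-r_0}.\tag{13}$$

Call $k\ge L$ *good* if $k-L$ and $k+L$ lie in the same $h_0$-block. All but $O(L\delta^{-q})$ indices are good. For good $k$, let $J_h$ be the $h$-block containing $k$. Then
$$\mathrm{Id}=(\mathrm{Id}-\Pi_{\min J_{h_0}})+\sum_{h=0}^{h_0}T_{h,J_h}.$$
Apply (10) and (11), with $S=\mathrm{Id}$, to the first term. Apply (12) to the others. Since $(h_0+1)\delta\lesssim1$,
$$b_k\lesssim\delta+\sum_{h,i}y_k(x^*_{h,J_h,i}).$$
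By (13) and $h_0\lesssim L$, the $(2j)$th powers of the last sum add up, over good $k$, to $O(L^{2j+1}\delta^{2j-r_0})$. Chebyshev's inequality proves (9). ∎

## 6. Extremal functions

In this section $G$ is free of rank $2$ and step $j$, and $v=\operatorname{ad}_{X_1}^{j-1}X_2$. Constants depend only on $j$.

**Proposition 6.1.** There are $K>1$ and $t_0>0$ with the following property. Let $p\in[1,2]$, let $N\ge1$ be an integer, and put $\varepsilon=\max\{\sqrt{p-1},N^{-1/2}\}$. Then some $F\in C_c^\infty(G)$ satisfies $\|\nabla F\|_p\le1$ and
$$\|\Delta_tF\|_p\gtrsim\varepsilon^{-\tau}N^{-1/2}\,t^{1/j}\qquad(t_0K^{-jN}\le t\le t_0).$$

This proves the optimality statements of Theorem 1, because $\mathcal V_{p,r}(F)\gtrsim_r\varepsilon^{-\tau}N^{1/r-1/2}$. For $p>1$, the choice $N=\lceil1/(p-1)\rceil$ gives the lower bound $(p-1)^{1/(2j)-1/r}$. For $p=1$, the lower bound is $N^{1/r-1/(2j)}$, which is unbounded if $r<2j$.

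*Proof.* Write $B=B(1)$ and $U=B(2)$. Fix a nonzero $\psi\in C_c^\infty(B(1/2))$. Choose $t_0$ so that $\exp(tv)\in B(1/2)$ for $|t|\le2t_0$. By compactness, $\|\Delta_t\psi\|_1\gtrsim1$ for $t\in[t_0,2t_0]$.

Put $\rho_k=K^{-k}$ and $\lambda=\lambda_0/(\varepsilon\sqrt N)\le\lambda_0$, where $\lambda_0$ will be small and $K\ge2$ large. Until $K$ is fixed in Step 2, implicit constants are independent of $K$ and $\lambda_0$.

Let $T_s$ be the shear $X_1\mapsto X_1$, $X_2\mapsto X_2-sX_1$. The automorphism $\alpha_{T_s}$ preserves Haar measure and fixes $v$.

**Step 1: construction.** Start with the first-layer coordinate $f_0=x_1$. We construct smooth functions $f_k$ such that $m_k=X_1f_k>0$ and, with $s_k=X_2f_k/m_k$,
$$|X_1w|\le\lambda/\rho_k,\qquad|(X_2-s_kX_1)w|\le\lambda/\rho_k\qquad\text{for }w\in\{\log m_k,\ s_k\}.\tag{14}$$
This holds for $k=0$. Suppose that it holds for $k$.

For $x\in G$, define a chart and a rescaled function by
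$$\Phi_x(y)=x\,\alpha_{\rho_kT_{s_k(x)}}(y),\qquad\tilde f=\frac{f_k\circ\Phi_x}{\rho_km_k(x)}.$$
Then $\nabla\tilde f=\tilde m\,(1,\tilde s)$, where $\tilde m=m_k\circ\Phi_x/m_k(x)$ and $\tilde s=s_k\circ\Phi_x-s_k(x)$. Both $\log\tilde m$ and $\tilde s$ vanish at $e$. By (14), their horizontal gradients have norm at most $\lambda(2+|\tilde s|)$. Grönwall's inequality along geodesics gives
$$|\nabla\tilde f-(1,0)|+\max_{a,b}|X_aX_b\tilde f|\lesssim\lambda\qquad\text{on }B(3).\tag{15}$$

Choose a maximal family of points $z_i\in B$ for which the boxes $R_i=\Phi_{z_i}(B)$ are disjoint. The family is finite, since the boxes have equal volume and lie in a bounded set. Put
$$f_{k+1}=f_k+g_k,\qquad g_k=\lambda\rho_k\sum_im_k(z_i)\,\psi\circ\Phi_{z_i}^{-1}.$$
In the chart at $z_i$, this replaces $\tilde f$ on $B$ by $\tilde f+\lambda\psi$, which also satisfies the bound (15).

For small $\lambda_0$, it follows that $m_{k+1}>0$ and $|s_{k+1}-s_k|\le1$. The derivatives in (14), computed for $f_{k+1}$, are $O(\lambda/\rho_k)$. So (14) holds for $k+1$ when $K$ is large.

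Since $|s_k|\le k$ and $\rho_k(1+k)\le1$, all boxes lie in $U$. Thus $f_k-f_0\in C_c^\infty(U)$.

**Step 2: vertical differences.** We first show that
$$\mu_k:=\sum_im_k(z_i)|R_i|\asymp1.$$
By (15) and integration by parts, $\mu_k\lesssim\int_Um_k=|U|$. Hence $\|g_k\|_1\lesssim\lambda\rho_k$ and $\|f_k-f_0\|_1\lesssim\lambda$. Testing $m_k=1+X_1(f_k-f_0)$ against a fixed nonnegative bump in $B$ now gives $\int_Bm_k\gtrsim1$, provided $\lambda_0$ is small.

For each $x\in B$, the box $\Phi_x(B)$ meets some $R_i$, by maximality. Then (15) gives $|s_k(x)-s_k(z_i)|\le1$. The metrics defining the two boxes therefore differ by a factor at most $2$, and so $x\in\Phi_{z_i}(B(3))$. Using (15) again, $\int_Bm_k\lesssim\mu_k$. This proves $\mu_k\asymp1$.

Since shears fix $v$, it follows that
$$\|\Delta_tg_k\|_1\lesssim\lambda\rho_k\min\{1,t\rho_k^{-j}\}\qquad(t>0).$$
When $t/\rho_k^j\in[t_0,2t_0]$, the differences of the individual bumps have disjoint supports, so $\|\Delta_tg_k\|_1\gtrsim\lambda\rho_k$. For the same $t$,
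$$\sum_{l\ne k}\|\Delta_tg_l\|_1\lesssim\lambda\rho_k/K.$$
Fix $K$ large. Then $F_0=\sum_{k<N}g_k$ satisfies $\|\Delta_tF_0\|_1\gtrsim\lambda t^{1/j}$ on each of these $N$ intervals.

Every $t\in[t_0K^{-jN},t_0]$ has an integer multiple $at$, with $1\le a\le2K^j$, in one of the intervals. Also, $\|\Delta_{at}F_0\|_1\le a\|\Delta_tF_0\|_1$, and $\Delta_tF_0$ is supported in $B(3)$. Hence
$$\|\Delta_tF_0\|_p\gtrsim\lambda t^{1/j}\qquad(t_0K^{-jN}\le t\le t_0).\tag{16}$$

**Step 3: the gradient.** Put
$$\mathcal E_k=\int_U\big((X_1f_k)^2+\varepsilon^2(X_2f_k)^2\big)^{p/2}.$$
In the chart at $z_i$, the integrand is $m_k(z_i)^p\,\Psi(\nabla\tilde f)$, where
$$\Psi(\xi)=\xi_1^p\varphi(\xi_2/\xi_1),\qquad\varphi(y)=\big(1+\varepsilon^2(s_k(z_i)+y)^2\big)^{p/2}.$$
For $|y|\le1$ we have $\varphi(y)\asymp\varphi(0)$, $|\varphi'|\lesssim\varepsilon\varphi$ and $|\varphi''|\lesssim\varepsilon^2\varphi$. With $y=\xi_2/\xi_1$, the three second derivatives of $\Psi$ are $\xi_1^{p-2}$ times
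$$p(p-1)\varphi-2(p-1)y\varphi'+y^2\varphi'',\qquad(p-1)\varphi'-y\varphi'',\qquad\varphi''.$$
Since $p-1\le\varepsilon^2$, they are $O(\varepsilon^2\varphi(0))$ on the disc $|\xi-(1,0)|\le1/4$.

Expand both $\Psi(\nabla\tilde f+\lambda\nabla\psi)$ and $\Psi(\nabla\tilde f)$ to first order about $(1,0)$. The affine terms have equal integrals over $B$, because $\int_B\nabla\psi=0$. By (15), the remainders are $O(\lambda^2\varepsilon^2\varphi(0))$, while $\Psi(\nabla\tilde f)\asymp\varphi(0)$. Summing over the boxes gives
$$\mathcal E_{k+1}\le(1+C\lambda^2\varepsilon^2)\,\mathcal E_k\le(1+C/N)\,\mathcal E_k.$$
So $\mathcal E_N\lesssim1$, and therefore $\|X_1F_0\|_p\lesssim1$ and $\|X_2F_0\|_p\lesssim1/\varepsilon$.

Finally, let $A=\operatorname{diag}(\varepsilon^{-1/j},\varepsilon^{1-1/j})$. Then $\alpha_A$ fixes $v$, and $\|A\nabla F_0\|_p\lesssim\varepsilon^{-1/j}$. Take $F$ to be $F_0\circ\alpha_A$, normalized so that $\|\nabla F\|_p=1$. The Jacobian factors cancel, and (16) gives
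$$\|\Delta_tF\|_p\gtrsim\lambda\varepsilon^{1/j}t^{1/j}=\lambda_0\,\varepsilon^{-\tau}N^{-1/2}t^{1/j}.\qquad∎$$

## 7. Proof of Theorem 3

### Lower bounds

By the theorems of Gromov and Mal'cev, $\Gamma$ has a finite-index subgroup $\Gamma_0$ that is a cocompact lattice in a nonabelian simply connected nilpotent Lie group $\mathcal N$. Fix a left-invariant Riemannian metric $d_{\mathcal N}$. On $\Gamma_0$, it is bi-Lipschitz equivalent to the word metric $d_W$ of $\Gamma$.

Choose $Y_1,Y_2$ in the Lie algebra $\mathfrak n$ so that $v=[Y_1,Y_2]\notin[\mathfrak n,[\mathfrak n,\mathfrak n]]$. We use two standard facts (see [R]): Haar measure is doubling, and $d_{\mathcal N}(e,\exp tv)\asymp\sqrt t$ for $t\ge1$.

We may assume that $n$ is large. Let $\phi:B_n\to L_p$ satisfy $\phi(e)=0$ and
$$d_W(x,y)\le\|\phi(x)-\phi(y)\|\le L\,d_W(x,y).$$
We may also assume that $L\le\sqrt n$.

Take $R=cn$, with $c$ so small that $\Gamma_0\cap B_{\mathcal N}(4R)\subset B_n$. Let $\xi:\mathcal N\to[0,1]$ be a $(1/R)$-Lipschitz cutoff that equals $1$ on $B_{\mathcal N}(3R)$ and vanishes outside $B_{\mathcal N}(4R)$. Then $\xi\phi$, extended by zero, is $O(L)$-Lipschitz on $\Gamma_0$.

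Choose $\chi\in C_c^\infty(\mathcal N)$ whose left $\Gamma_0$-translates form a partition of unity, and put
$$f(x)=\sum_{g\in\Gamma_0}\chi(g^{-1}x)\,\xi(g)\phi(g).$$
Then $f$ is supported in $B_{\mathcal N}(5R)$, and $|\nabla f|\lesssim L$. On $B_{\mathcal N}(2R)$, it differs by $O(L)$ from the value of $\phi$ at a nearest lattice point. Hence
$$\|\Delta_tf(x)\|\gtrsim\sqrt t\qquad\text{for }x\in B_{\mathcal N}(R)\text{ and }CL^2\le t\le c'n^2.$$
By doubling, $L\,\mathcal V_{p,r}(f)\gtrsim(\log n)^{1/r}\|\nabla f\|_p$ for $r\ge2$, where $j=2$.

The $L_p$-valued form of (2), with $r=4$ and $r=2$, now gives (3). The same argument with Theorem 2(a) gives the bound for $L_1(X)$.

### The upper bound for the Heisenberg group

Take $j=2$ and $F$ as in Proposition 6.1, and put $b=(\varepsilon N)^{-1/2}\le1$. Write elements of $G$ as $g=\exp(w+tv)$ with $w\in\mathbb R^2$, so that $d(e,g)\asymp|w|+\sqrt{|t|}$. Define
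$$\Theta(g)=\big(F(\,\cdot\,g),\ w\big)\in L_p(G)\oplus_p\ell_p^2.$$
The distance induced by $\Theta$ is left-invariant.

The function $\ell(g)=\|F(\,\cdot\,g)-F\|_p$ is symmetric and subadditive, and $\ell(g)\le d(e,g)$. So $\Theta$ is $O(1)$-Lipschitz. If $t=0$ or $t_0K^{-2N}\le|t|\le t_0$, then
$$\ell(g)+2|w|\ge\ell(\exp tv)+|w|\gtrsim b\,d(e,g).$$

The discrete Heisenberg group is the lattice generated by $\exp X_1$ and $\exp X_2$. For $x,y\in B_n$, the element $x^{-1}y$ has $t\in\frac12\mathbb Z$ and $|t|\lesssim n^2$. After dilation by $c/n$, with $c$ small, all these elements satisfy the preceding condition for some $N\asymp\log n$. Therefore $\Theta\circ\delta_{c/n}$ embeds $B_n$ with distortion at most a constant multiple of
$$1/b=\max\{N^{1/4},\ (p-1)^{1/4}N^{1/2}\}.$$
This matches (3). ∎

## References

[ANT] T. Austin, A. Naor, R. Tessera, *Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces*, Groups Geom. Dyn. 7 (2013).

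[BCL] K. Ball, E. Carlen, E. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115 (1994).

[ChK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[CK] J. Cheeger, B. Kleiner, *Differentiating maps into $L^1$, and the geometry of BV functions*, Ann. of Math. 171 (2010).

[CKR] G. Calinescu, H. Karloff, Y. Rabani, *Approximation algorithms for the 0-extension problem*, SIAM J. Comput. 34 (2005).

[EGLNN] S. Eriksson-Bique, C. Gartland, E. Le Donne, L. Naples, S. Nicolussi Golo, *Nilpotent groups and biLipschitz embeddings into $L^1$*, arXiv:2112.11402.

[F] T. Figiel, *On the moduli of convexity and smoothness*, Studia Math. 56 (1976).

[FSS] B. Franchi, R. Serapioni, F. Serra Cassano, *Rectifiability and perimeter in the Heisenberg group*, Math. Ann. 321 (2001).

[LN] V. Lafforgue, A. Naor, *Vertical versus horizontal Poincaré inequalities on the Heisenberg group*, Israel J. Math. 203 (2014); arXiv:1212.2107.

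[NT] A. Naor, T. Tao, *Random martingales and localization of maximal inequalities*, J. Funct. Anal. 259 (2010).

[NY1] A. Naor, R. Young, *Vertical perimeter versus horizontal perimeter*, Ann. of Math. 188 (2018).

[NY2] A. Naor, R. Young, *Foliated corona decompositions*, Acta Math. 229 (2022); arXiv:2004.12522.

[P] G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975).

[R] S.-Y. Ryoo, *Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces*, arXiv:2207.11305.

[RX] É. Ricard, Q. Xu, *A noncommutative martingale convexity inequality*, Ann. Probab. 44 (2016).
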